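# Supersingular curves in almost every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Van der Geer and van der Vlugt proved that supersingular curves of every genus exist in characteristic 2. In a fixed odd characteristic $p$, such curves were known for infinitely many genera. We prove that they exist, over $\mathbb F_p$, for a set of genera of density $1$ whenever $p\equiv3\pmod4$ and $p>3$. For $p\equiv1\pmod4$ we obtain lower density at least $1-1/(2p)$, and for $p=3$ at least $1/3$. We also prove that, for almost all $g$, a supersingular curve of genus $g$ exists in a proportion $1-o(1)$ of all characteristics.

## 1. Introduction

Curves are smooth, projective and geometrically connected. A curve over $\mathbb F_q$ is *supersingular* if each of its Frobenius eigenvalues is $\sqrt q$ times a root of unity. The main open question about these curves is the following (see [Pr, §2.3]).

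> Given a prime $p$ and an integer $g\ge1$, is there a supersingular curve of genus $g$ in characteristic $p$?

Let $G_p$ be the set of $g$ for which the answer is yes.

### Previous results

Van der Geer and van der Vlugt [GV2] proved that $G_2=\mathbb N$. The following is known for odd $p$.

* **Small genus.** All $g\le4$ lie in $G_p$, by work of Deuring, Serre, Ibukiyama–Katsura–Oort, Oort, and Kudo–Harashita–Senda. Booher and Pries proved that $5\in G_p$ for $p\equiv3\pmod4$. Re found examples for all but 16 pairs with $g\le100$ and $p\le23$. See [BP1, §1] for these results.
* **Artin–Schreier curves.** The numbers $p^h(p-1)/2$ lie in $G_p$ [GV1]. So do the numbers $\delta p(p-1)^2/2$, where $\delta$ has only the digits 0 and 1 in base $p$ (Karemaker–Pries [Pr, §2.6]).
* **Quotients of Fermat and Hermitian curves.** These give further infinite families [GSX, LMPT, Sch]. For example, $g\in G_p$ if $2g+1$ divides some $p^h+1$. This accounts for $\asymp x/(\log x)^{2/3}$ genera up to $x$ [Mo].

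To my knowledge, $G_p$ was not known to have positive density for any odd $p$.

One can also fix $g$ and vary $p$. Let $\delta(g)$ be the lower natural density, among the primes, of those $p$ for which some abelian cover of $\mathbb P^1$ over $\overline{\mathbb F}_p$, branched at exactly three points, is supersingular of genus $g$. Booher and Pries [BP2] determined these primes for $5\le g\le10$ and found their density to be larger than expected. Schmidt [Sch] continued this study.

### New results

All our curves are smooth models of equations

$$Y^m=X^a(X^N-1).\tag{1}$$

For an odd prime $p$, call $g$ *admissible* unless

* $p\equiv1\pmod4$ and $g$ is an odd multiple of $p$, or
* $p=3$ and $3\nmid g$.

**Theorem 1.** *Let $p$ be an odd prime. For all admissible $g$ outside a set of natural density zero, some curve (1) over $\mathbb F_p$ is supersingular of genus $g$. In particular:*

1. *$G_p$ has density $1$ if $p\equiv3\pmod4$ and $p>3$;*
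2. *$G_p$ has lower density at least $1-\frac1{2p}$ if $p\equiv1\pmod4$;*
3. *$G_3$ has lower density at least $\frac13$.*

*For each fixed $v\ge0$, the number of admissible exceptions $g\le x$ with $p^v\,\|\,g$ is $O_{p,v}\big(x/(\log\log x)^c\big)$, where $c=c(p,v)>0$.*

**Theorem 2.** *For every $\varepsilon>0$, we have $\delta(g)>1-\varepsilon$ for all $g$ outside a set of natural density zero. In particular, $\limsup_{g\to\infty}\delta(g)=1$.*

Thus the question has a positive answer for almost every genus when $p\equiv 3\pmod 4$ and $p>3$, and for almost every genus prime to $p$ whenever $p\ge5$. I do not prove that $G_p=\mathbb N$ for any odd $p$. Section 6 explains why the method misses the inadmissible genera.

### Method

One step of our proof resembles an idea of Helleseth, Kholosha and Johanssen [HKJ]. They study an exponential sum with the non-quadratic exponent $(2^{nk}+1)/(2^k+1)$. A power substitution converts it into sums attached to quadratic forms, and a divisibility argument makes it unnecessary to compute their signs directly.

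We treat (1) in a similar way. The degree of the substitution can be arbitrarily large, so $N$ is an almost free parameter, provided $m$ divides some $p^h+1$. The genus is $N(m-1)/2$. The link between quadratic forms and supersingularity is due to [GV1], and quotients of this kind are familiar from the theory of maximal curves. The new step is to show that these curves reach almost all genera.

For this we need a divisor $m-1$ of $2g$ such that $m$ has only large prime factors and divides some $p^h+1$. Prime values of $m$ do not suffice, because few integers have a large shifted-prime divisor [EW]. We instead build $m$ from a set of primes of density $5/16$. A number of size $y$ is composed of these primes with probability about $(\log y)^{-11/16}$. A typical integer has about $(\log y)^{\log2}$ divisors up to $y$. The proof works because

$$11/16=0.6875<0.69<\log2.$$

The threshold $\log2$ for divisor problems goes back to Erdős [Er]. Our argument over successive ranges of primes is in the spirit of Maier and Tenenbaum [MT].

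The letters $\ell,r,s$ always denote primes, $\tau$ is the divisor function, and $\varphi$ is Euler's function.

## 2. The curves

To prove both theorems together, we call $u$ a *base* if it is either an odd prime or an element of $\widehat{\mathbb Z}^\times$.

A pair $(m,N)$ of positive integers with $m\ge3$ is *$u$-good* if $u$ is invertible modulo $mN$ and

* **(G1)** $u^h\equiv-1\pmod m$ for some $h\ge1$;
* **(G2)** $\operatorname{ord}_\ell(u)\nmid\varphi(N)$ for every prime $\ell\mid m$.

This property depends only on $u$ modulo $mN$.

**Proposition 3.** *Let $p$ be an odd prime and let $(m,N)$ be $p$-good. For a suitable $a$, the curve (1) over $\mathbb F_p$ is supersingular of genus $N(m-1)/2$. Over $\overline{\mathbb F}_p$ it is an abelian cover of $\mathbb P^1$ branched at exactly three points.*

*Proof.* Put $q=p^{\varphi(N)}$ and $k=(q-1)/N$. By (G2), $\gcd(k,m)=1$. Choose $a\ge1$ and $e\ge0$ with $ak=1+em$. By (G1), write $p^h+1=fm$. Let $C$ be the curve (1).

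Both $a$ and $a+N\equiv aq\pmod m$ are prime to $m$, and $p\nmid mN$. So the degree-$m$ map $X:C\to\mathbb P^1$ is totally and tamely ramified over $0$, $\infty$ and the $N$th roots of unity, and is unramified elsewhere. The Riemann–Hurwitz formula gives

$$2g(C)-2=-2m+(N+2)(m-1),$$

that is, $2g(C)=N(m-1)$.

Put $t=X^N$. Then $Y^{mN}=t^a(t-1)^N$. Hence $\overline{\mathbb F}_p(X,Y)$ is a Kummer extension of $\overline{\mathbb F}_p(t)$, branched exactly at $0,1,\infty$.

Now consider the curve

$$H:\quad S^q-S=V^{p^h+1}.$$

The substitution $X=S^k$, $Y=S^eV^f$ defines a nonconstant map $H\to C$, because

$$X^a(X^N-1)=S^{em}(S^q-S)=Y^m.$$

The Jacobian of $C$ is therefore an isogeny factor of the Jacobian of $H$. It suffices to show that $H$ is supersingular.

The affine model of $H$ is smooth. There is one point at infinity, since $\gcd(q,p^h+1)=1$. Let $F=\mathbb F_{q^j}$, and let $\psi$ be its canonical additive character. Then

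$$\#H(F)=1+q^j+\sum_{c\in\mathbb F_q^\times}\ \sum_{V\in F}\psi\big(cV^{p^h+1}\big).$$

The function $\operatorname{Tr}_{F/\mathbb F_p}(cV^{p^h+1})$ is a quadratic form over $\mathbb F_p$. After diagonalizing it, the inner sum is a product of $[F:\mathbb F_p]$ factors, each equal to $p$ or $\pm\sqrt{\pm p}$. So it is $q^{j/2}$ times an algebraic integer.

Write the Frobenius eigenvalues of $H/\mathbb F_q$ as $\beta_i\sqrt q$. We have shown that $\sum_i\beta_i^j$ is an algebraic integer for every $j\ge1$. For every non-archimedean absolute value, the power series of $\sum_i\beta_iz/(1-\beta_iz)$ thus converges on $|z|<1$. This rational function has no pole there, so $|\beta_i|\le1$. Hence each $\beta_i$ is an algebraic integer. All its conjugates have complex modulus 1 by Weil's theorem, so it is a root of unity. ∎

For example, $(5,3)$ is $7$-good. It gives the supersingular curve $Y^5=X(X^3-1)$ of genus 6 over $\mathbb F_7$, although no power of 7 is $-1$ modulo 15.

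## 3. A theorem on divisors

Fix a set $\mathcal P$ of odd primes, a modulus $M$ divisible by 4, and a Dirichlet character $\chi$ modulo $M$ that equals 1 on $\mathcal P$. Call an integer $c$ *allowed* if $c\equiv3\pmod4$ and $\chi(c)=1$. We assume that allowed integers exist and that the following three conditions hold.

**(A)** We have
$$\sum_{\ell\in\mathcal P,\ \ell\le z}\frac1\ell=\frac5{16}\log\log z+O(1).$$

**(B)** There is a constant $\theta>0$ with the following property. For $U\ge2$ and $(j,M)=1$, put
$$\Delta(U;j)=\max_c\left|\#\{\ell\in\mathcal P\cap(U,2U]:\ell\equiv c\ (\mathrm{mod}\ Mj)\}-\frac{\theta}{\varphi(Mj)}\int_U^{2U}\frac{dt}{\log t}\right|,$$
where $c$ runs over the allowed integers prime to $j$. Then, for every $A>0$,
$$\sum_{j\le Z^{1/4},\ (j,M)=1}\ \sup_{2\le U\le Z}\Delta(U;j)\ll_A\frac Z{(\log Z)^A}.$$

**(C)** We are given a positive even divisor $b$ of $M$ and an integer $\mu$ with $\chi(\mu)=1$. For every $m\equiv\mu\pmod M$, the number $(m-1)/b$ is an integer prime to $M$.

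Implied constants may depend on these data. Write $\mathcal P_{>w}=\mathcal P\cap(w,\infty)$ and
$$w(x)=\exp\big((\log\log x)^3\big).$$

**Theorem 4.** *There is $c>0$ such that all but $O\big(x/(\log\log x)^c\big)$ integers $n\le x$ have a divisor $D$ for which every prime factor of $bD+1$ lies in $\mathcal P_{>w(x)}$.*

### 3.1. Tools

We use the theorems of Mertens, Siegel–Walfisz and Bombieri–Vinogradov in their usual forms [IK], together with the following three results.

**Upper bound sieve** [HR, Theorem 2.2]. Take an interval of length $T\ge y^2$, and remove $\nu(r)\le3$ residue classes modulo each prime $r\le y$. The number of remaining integers is
$$\ll T\exp\Big(-\sum_{r\le y}\nu(r)/r\Big).$$

**Fundamental lemma** [IK, Fundamental Lemma 6.3]. There is an absolute constant $\lambda\ge1$ with the following property. Let $\Pi$ be a product of distinct odd primes not exceeding $y$. Suppose that, for each $k\mid\Pi$, a finite sequence of integers has $Q\gamma(k)+e_k$ terms divisible by $k$. Here $Q>0$, and $\gamma$ is multiplicative with $0\le\gamma(r)\le1/(r-1)$. Then the number of terms prime to $\Pi$ is at least
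$$\frac Q2\prod_{r\mid\Pi}(1-\gamma(r))-\sum_{k\mid\Pi,\ k\le y^\lambda}|e_k|.$$

**The Kubilius model** [Ku, Te]. Let $Z_r$ be independent random variables with $\Pr(Z_r=i)=(1-1/r)r^{-i}$ for $i\ge0$. Let $n$ be a uniformly random integer in $[1,x]$, and let $2\le z\le x$. The total variation distance between the vector of valuations $(v_r(n))_{r\le z}$ and $(Z_r)_{r\le z}$ is $O(e^{-c_0\log x/\log z})$, for an absolute $c_0>0$.

In this model, put
$$\mathbf n(w,W)=\prod_{w<r\le W}r^{Z_r}.$$

### 3.2. One range of primes

**Lemma 5.** *There is $\delta_0>0$ such that the following holds for all large $w$. If $\log W=(\log w)^{402}$, then with probability at least $\delta_0$ the integer $\mathbf n(w,W)$ has a divisor $D$ for which every prime factor of $bD+1$ lies in $\mathcal P_{>w}$.*

*Proof.* Define $y,\Lambda,\eta,K$ by
$$\log y=(\log w)^{401},\qquad \Lambda=\frac{\log y}{\log w},\qquad \eta=\frac{\Lambda^{5/16}}{\log y},\qquad K=4\lambda+38.$$
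Then $\eta=(\log w)^{-276}=\Lambda^{-0.69}$. For large $w$ we have $y^{2K}\le W$ and $\max(M,\log y)<w$.

Let $n_0$ be the product of the primes $r\in(w,y]$ with $Z_r\ge1$. These primes occur independently, each with probability $1/r$. We will find $D=dt$, where $d\mid n_0$ and $t=\mathbf n(y,y^{2K})$.

For $j$ and $d$ prime to $M$, put
$$\mathcal E(j)=\sup_{y^{K-6}\le U\le y^{2K+9}}\frac{\Delta(U;j)}U,\qquad R(d)=\sum_{k\le y^\lambda,\ (k,M)=1}\mathcal E(dk).$$
For $h\ne0$, put $\sigma(h)=\exp\big(\sum_{r\mid h}1/r\big)$.

**Step 1. Typical values of $n_0$.** We claim that, for a suitable constant $C_1$, the following hold together with probability at least $1/2$:

* (i) $\tau(n_0)\ge1/\eta$;
* (ii) $n_0\le y^8$;
* (iii) $\sum_{d,d'\mid n_0,\ d\ne d'}\sigma(d-d')\le C_1\tau(n_0)^2$;
* (iv) $R(d)\le d^{-1}(\log y)^{-3}$ for every $d\mid n_0$.

*Condition (i).* The number of prime factors of $n_0$ has mean $\log\Lambda+O(1)$, and its variance is at most its mean. Since $\log2>0.69$, Chebyshev's inequality shows that (i) fails with probability $o(1)$.

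*Condition (ii).* We have $\mathbb E\log n_0\le\sum_{r\le y}(\log r)/r\le2\log y$. So (ii) fails with probability at most $1/4$.

*Condition (iii).* For $0<|h|\le y^8$, let $B=\sum_{r\mid h}(\log r)/r$. In the sum $\sum_{r\mid h}1/r$, the primes $r\le e^{B+1}$ contribute at most $\log(B+1)+O(1)$. The others contribute at most $B/(B+1)$. Hence $\sigma(h)\ll1+B$. The primes $r>\log y$ contribute at most $\log|h|/\log y\le8$ to $B$. Therefore
$$\sigma(h)\ll1+\sum_{r\mid h,\ r\le\log y}\frac{\log r}r.\tag2$$

For $r\le\log y$, let $\rho_r$ be the proportion of ordered pairs of divisors of $n_0$ that are congruent modulo $r$. By orthogonality of characters,
$$\rho_r=\frac1{r-1}\sum_{\xi\bmod r}\ \prod_{s\mid n_0}\frac{1+\operatorname{Re}\xi(s)}2.$$
Since $r\le(\log w)^{401}$, the Siegel–Walfisz theorem gives $\sum_{w<s\le y}\xi(s)/s=O(1)$, uniformly for nonprincipal $\xi$. For such $\xi$, the expectation of the product above is
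$$\prod_{w<s\le y}\Big(1-\frac{1-\operatorname{Re}\xi(s)}{2s}\Big)\ll\Lambda^{-1/2}.$$
Thus $\mathbb E\rho_r\le1/(r-1)+O(\Lambda^{-1/2})$, and
$$\mathbb E\sum_{r\le\log y}\frac{\log r}r\,\rho_r\ll1+\Lambda^{-1/2}\log\log y\ll1.$$
By Markov's inequality, this last sum is bounded by a constant with probability at least $7/8$. That bound, (ii) and (2) imply (iii).

*Condition (iv).* Note that $(K-6)/4=\lambda+8$. Applying (B) on $O(\log y)$ dyadic ranges of $U$ gives
$$\sum_{j\le y^{\lambda+8}}\mathcal E(j)\ll_A(\log y)^{-A}$$
for every $A$. Here and in the next display, the summation variables are prime to $M$. Trivially $\mathcal E(j)\ll1/j$ in this range. By Cauchy–Schwarz and $\sum_{j\le z}\tau(j)^2/j\ll(\log z)^4$, we get
$$\mathbb E\sum_{d\mid n_0,\ d\le y^8}dR(d)\le\sum_{d\le y^8}R(d)\le\sum_{j\le y^{\lambda+8}}\tau(j)\mathcal E(j)\ll(\log y)^{-4}.$$
So the probability that (ii) holds and (iv) fails is $o(1)$.

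The total probability of failure is at most $1/4+1/8+o(1)$, which proves the claim.

From now on, fix $n_0$ satisfying (i)–(iv). All estimates below are uniform in $n_0$. By (ii),
$$\sum_{r\mid n_0}\frac1r\le\frac{8\log y}w\ll1.\tag3$$

Let $T$ be a power of 2 with $y^K\le T\le y^{2K}/2$. For $d\mid n_0$, let $A_d$ be the set of integers $t\in(T,2T]$ such that $t$ has no prime factor $\le y$ and every prime factor of $bdt+1$ lies in $\mathcal P_{>w}$.

**Step 2. A lower bound for $|A_d|$.** We show that
$$|A_d|\gg\frac{\eta T}{\log y}.\tag4$$
To do this, we construct values $bdt+1=m_0\ell$ with $m_0$ small and $\ell$ a large prime.

Let $\mathcal M$ be the set of $m_0\le y^6$ that are prime to $n_0$, have all prime factors in $\mathcal P_{>w}$, and satisfy $m_0\equiv-\mu\pmod4$. We first show that
$$\sum_{m_0\in\mathcal M}\frac1{m_0}\gg\Lambda^{5/16}.\tag5$$

Consider the squarefree products $m_1$ of primes in $\mathcal P\cap(w,y]$ not dividing $n_0$, and give $m_1$ the weight $1/m_1$. By (A) and (3), the total weight is $\asymp\Lambda^{5/16}$. The weighted mean of $\log m_1$ is at most $\sum_{r\le y}(\log r)/(r+1)\le2\log y$. Hence the $m_1\le y^4$ carry at least half of the weight.

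If such an $m_1$ is $\equiv-\mu\pmod4$, then $m_1\in\mathcal M$. Otherwise $m_1s\in\mathcal M$ for every $s\in\mathcal P\cap(y,y^2]$ with $s\equiv3\pmod4$. The reciprocals of these primes $s$ have sum $\gg1$, by (B) with $j=1$. All the integers so obtained are distinct, and (5) follows.

Now fix $m_0\in\mathcal M$ and put $U=(bdT+1)/m_0$, so that $y^{K-6}\le U\le y^{2K+9}$. Let $\mathcal L$ be the set of $\ell\in\mathcal P\cap(U,2U]$ with
$$m_0\ell\equiv\mu\pmod M,\qquad m_0\ell\equiv1\pmod d.$$
The first congruence puts $\ell$ in an allowed class, since $\chi(m_0)=\chi(\mu)=1$ and $m_0\equiv-\mu\pmod4$. For $\ell\in\mathcal L$, put
$$t(\ell)=\frac{m_0\ell-1}{bd}.$$
By (C), this is an integer prime to $M$, and it is also prime to $m_0$. It satisfies $T<t(\ell)\le2T+1/(bd)$, so it lies in $(T,2T]$.

Let $\Pi$ be the product of the primes $r\le y$ not dividing $Mm_0$. For $k\mid\Pi$, we have $k\mid t(\ell)$ exactly when $m_0\ell\equiv1\pmod{dk}$. The number of such $\ell\in\mathcal L$ is therefore $Q\gamma(k)+e_k$, where
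$$Q=\frac\theta{\varphi(Md)}\int_U^{2U}\frac{dt}{\log t},\qquad \gamma(k)=\frac{\varphi(d)}{\varphi(dk)},\qquad |e_k|\le U\mathcal E(dk).$$
The function $\gamma$ is multiplicative, and $\gamma(r)\in\{1/r,\,1/(r-1)\}$. Also $Q\gg U/(d\log y)$ and $\prod_{r\mid\Pi}(1-\gamma(r))\gg1/\log y$.

By the fundamental lemma and (iv), the number of $\ell\in\mathcal L$ for which $t(\ell)$ has no prime factor $\le y$ is at least
$$\frac{c_1U}{d(\log y)^2}-\frac U{d(\log y)^3}\gg\frac T{m_0(\log y)^2},$$
where $c_1>0$ is a constant. Each such $t(\ell)$ lies in $A_d$.

Since $\ell>y^{K-6}>m_0$, the prime $\ell$ is the largest prime factor of $bd\,t(\ell)+1$. So distinct pairs $(m_0,\ell)$ give distinct elements of $A_d$. Summing over $m_0$ and using (5) proves (4).

**Step 3. Upper bounds.** Let $d\ne d'$ be divisors of $n_0$, and let $t\in A_d\cap A_{d'}$. For every $r\le y$, the integer $t$ avoids the class $0$ modulo $r$. If moreover $r\notin\mathcal P_{>w}$ and $r\nmid bn_0$, it also avoids the nonzero classes $-(bd)^{-1}$ and $-(bd')^{-1}$. These two classes are distinct unless $r\mid d-d'$.

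By (A) and (3),
$$\sum_{r\le y,\ r\notin\mathcal P_{>w},\ r\nmid bn_0}\frac1r=\log\log y-\frac5{16}\log\Lambda+O(1)=\log\frac1\eta+O(1).$$
The upper bound sieve, applied to $A_d\cap A_{d'}$ and in the same way to $A_d$ alone, gives
$$|A_d\cap A_{d'}|\ll\frac{\eta^2T}{\log y}\,\sigma(d-d'),\qquad |A_d|\ll\frac{\eta T}{\log y}.\tag6$$

**Step 4. Conclusion.** Put $\tau_0=\tau(n_0)$. By Cauchy–Schwarz, (4), (6), (iii) and (i),
$$\Big|\bigcup_{d\mid n_0}A_d\Big|\ge\frac{\big(\sum_d|A_d|\big)^2}{\sum_{d,d'}|A_d\cap A_{d'}|}\gg\frac{(\tau_0\eta)^2}{\tau_0\eta+(\tau_0\eta)^2}\cdot\frac T{\log y}\gg\frac T{\log y}.$$

There are $\gg\log y$ choices of $T$. Let $\mathcal T$ be the union of the sets $A_d$ over all $d$ and all $T$. Then $\sum_{t\in\mathcal T}1/t\gg1$.

Each $t\in\mathcal T$ has all its prime factors in $(y,y^{2K}]$. The variable $\mathbf n(y,y^{2K})$ is independent of $n_0$, and
$$\Pr\big(\mathbf n(y,y^{2K})=t\big)=\frac1t\prod_{y<r\le y^{2K}}\Big(1-\frac1r\Big)\gg\frac1t.$$
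So, given $n_0$, we have $\mathbf n(y,y^{2K})\in\mathcal T$ with probability $\gg1$. In that event, $D=d\cdot\mathbf n(y,y^{2K})$ has the required property for some $d\mid n_0$. Together with Step 1, this proves the lemma. ∎

### 3.3. Proof of Theorem 4

Put $w_0=w(x)$ and $\log w_{j+1}=(\log w_j)^{402}$. Let $J=\lfloor\frac17\log\log\log x\rfloor$. Since $402<e^6$, for large $x$ we have
$$\log\log w_J=3\cdot402^J\log\log\log x\le3(\log\log x)^{6/7}\log\log\log x\le\tfrac12\log\log x.$$

The variables $\mathbf n(w_j,w_{j+1})$, for $0\le j<J$, are independent. By Lemma 5, the probability that none of them has a divisor of the required kind is at most
$$(1-\delta_0)^J\ll(\log\log x)^{-c}$$
for some $c>0$. This event depends only on the $Z_r$ with $r\le w_J$. Since $\log w_J\le\sqrt{\log x}$, the Kubilius model transfers the bound to the integers $n\le x$, with an error $O(e^{-c_0\sqrt{\log x}})$ in the probability. ∎

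## 4. The order condition

Theorem 4 will supply (G1). To obtain (G2), we use one more hypothesis on the base $u$.

**(D)** The sum of $\ell^{-3/4}$ over the primes with $\operatorname{ord}_\ell(u)\le\ell^{1/3}$ converges.

**Lemma 6.** *Assume (D), and fix $B\ge1$. There are only $O(x/\log x)$ pairs $(m,N)$ with $mN\le Bx$ such that $\operatorname{ord}_\ell(u)\mid\varphi(N)$ for some prime $\ell>w(x)$ dividing $m$.*

*Proof.* Put $L=\log x$, $z=L^4$ and $w=w(x)$. For each $\ell$, the number of pairs with $\ell\mid m$ and $mN\le Bx$ is $O(xL/\ell)$. So any set of primes $\ell$ with reciprocal sum $O(L^{-2})$ contributes $O(x/L)$ pairs. We split the primes $\ell\in(w,Bx]$ into three classes.

*Class 1: $\operatorname{ord}_\ell(u)\le\ell^{1/3}$.* By (D), the reciprocal sum is $O(w^{-1/4})=O(L^{-2})$.

*Class 2: $\operatorname{ord}_\ell(u)>\ell^{1/3}$, and this order has no prime factor above $z$.* Then $\ell-1$ is a multiple of some $f>w^{1/3}$ with no prime factor above $z$. The reciprocal sum is therefore $\ll L\sum_f1/f$, where $f$ runs over all such integers. With $\epsilon=1/\log z$,
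$$\sum_f\frac1f\le w^{-\epsilon/3}\prod_{s\le z}(1-s^{\epsilon-1})^{-1}\ll e^{-(\log L)^2/12}(\log z)^3\ll L^{-3}.$$
So the reciprocal sum is again $O(L^{-2})$.

*Class 3: $\operatorname{ord}_\ell(u)$ has a prime factor $s>z$.* If $s\mid\varphi(N)$, then $s^2\mid N$ or $N$ has a prime factor $\equiv1\pmod s$. For $1\le Y\le Bx$, the number of such $N\le Y$ is at most
$$\frac Y{s^2}+\sum_{1\le i\le Y}\frac Y{is}\ll\frac{YL}z.$$
Summing over the multiples $m$ of $\ell$ gives $O(xL^2/(z\ell))$ pairs. Summing over $\ell$ gives $O(x/L)$. ∎

For a base $u$, define
$$\mathcal P(u)=\{\ell\text{ odd}:\ \ell\not\equiv1\ (\mathrm{mod}\ 8),\ -u\text{ is a nonzero fourth power modulo }\ell\}.$$

**Proposition 7.** *Suppose that $u$ satisfies (D), and that the hypotheses of Section 3 hold for $\mathcal P=\mathcal P(u)$ with a given $b$. Consider the integers $n\le x$ modulo which $u$ is invertible. For all but $O\big(x/(\log\log x)^c\big)$ of them, there is a $u$-good pair $(m,N)$ with $N(m-1)=bn$.*

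*Proof.* Discard the exceptions in Theorem 4. For each remaining $n$, take the divisor $D$ given there, and put $m=bD+1$ and $N=n/D$. Then $m\ge3$, $N(m-1)=bn$, and $u$ is invertible modulo $mN$.

Let $\ell\mid m$. Since $8\nmid\ell-1$, every fourth power in $\mathbb F_\ell^\times$ has odd order. Thus $-u$ has odd order modulo $\ell$, and hence modulo every power of $\ell$. So $-u$ has odd order $h$ modulo $m$, which gives $u^h\equiv-1\pmod m$. This is (G1).

The pair $(m,N)$ determines $n$ and satisfies $mN\le(b+1)x$. Every prime factor of $m$ exceeds $w(x)$. By Lemma 6, (G2) fails for only $O(x/\log x)$ values of $n$. ∎

## 5. Proofs of the main theorems

### Proof of Theorem 1

Fix an odd prime $p$ and an integer $v\ge0$, with $v\ge1$ if $p=3$. Put
$$b=\begin{cases}4p^v&\text{if }v\ge1\text{ and }p\equiv1\pmod4,\\ 2p^v&\text{otherwise,}\end{cases}\qquad M=2pb.$$
The admissible $g$ with $p^v\,\|\,g$ are exactly the numbers $bn/2$ with $p\nmid n$.

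Let $\chi$ be the character modulo $M$ given by the Jacobi symbol $\chi(c)=\left(\frac{-p}c\right)$ for positive $c$ prime to $M$. By quadratic reciprocity,
$$\chi(c)=\begin{cases}\left(\frac cp\right)&\text{if }p\equiv3\pmod4,\\[2pt] (-1)^{(c-1)/2}\left(\frac cp\right)&\text{if }p\equiv1\pmod4.\end{cases}$$
This character equals 1 on $\mathcal P(p)$. The allowed classes form a quarter of the reduced classes modulo $M$. We now check (A)–(D) for $u=p$.

*Condition (A).* Modulo a prime $\ell\equiv3\pmod4$, squares and fourth powers coincide. So the members of $\mathcal P(p)$ that are $3$ modulo 4 are exactly the allowed primes. They contribute $\frac14\log\log z+O(1)$.

The other members are, with finitely many exceptions, the primes that split completely in $F=\mathbb Q(i,\sqrt[4]{-p})$ but not in $F(\zeta_8)$. These Galois fields have degrees 8 and 16. Indeed, $p$ is unramified in $\mathbb Q(\zeta_8)$, so $X^4+p$ is Eisenstein at each prime above $p$. By the prime ideal theorem, the completely split primes in a Galois field of degree $n$ have reciprocal sum $\frac1n\log\log z+O(1)$. The total coefficient is therefore
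$$\frac14+\frac18-\frac1{16}=\frac5{16}.$$

*Condition (B).* Every allowed prime lies in $\mathcal P(p)$. So (B), with $\theta=1$, follows from the Bombieri–Vinogradov theorem.

*Condition (C).* If $v\ge1$, take $\mu=1+b$. Then $\chi(\mu)=1$, and $m\equiv\mu\pmod M$ implies $(m-1)/b\equiv1\pmod{2p}$.

If $v=0$, then $p\ge5$, $b=2$ and $M=4p$. Take $\mu\equiv3\pmod4$. Modulo $p$, take $\mu\equiv4$ if $p\equiv3\pmod4$, and take $\mu$ to be a quadratic nonresidue if $p\equiv1\pmod4$. In both cases $\chi(\mu)=1$ and $\mu\not\equiv1\pmod p$. So $(m-1)/2$ is prime to $2p$ whenever $m\equiv\mu\pmod M$.

*Condition (D).* The primes $\ell\le Z$ with $\operatorname{ord}_\ell(p)\le\ell^{1/3}$ divide $\prod_{i\le Z^{1/3}}(p^i-1)$. There are thus $O(Z^{2/3})$ of them, and (D) follows by partial summation.

Propositions 7 and 3 now give the stated bound for each fixed $v$. The multiples of $p^V$ have density $p^{-V}$. So the set of all admissible exceptions has upper density at most $p^{-V}$ for every $V$, and hence has density zero. ∎

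### Proof of Theorem 2

Choose $u\in\widehat{\mathbb Z}^\times$ according to Haar probability measure. Take $M=4$, $\chi$ principal, $b=2$ and $\mu=3$. Then (C) holds. We show that (A), (B) and (D) hold almost surely.

The events $\ell\in\mathcal P(u)$ are independent. Their probabilities are $1/2$ for $\ell\equiv3\pmod4$, $1/4$ for $\ell\equiv5\pmod8$, and $0$ otherwise.

*Condition (A).* The sum in (A) has expectation $\frac5{16}\log\log z+O(1)$. The variances of its terms have a finite sum. By Kolmogorov's convergence theorem, the centred series converges almost surely. This gives (A).

*Condition (B).* Take positive integers $Z$, $V\le2Z$ and $j\le Z$, and a class $c$ modulo $4j$ with $c\equiv3\pmod4$. By Hoeffding's inequality,
$$\Big|\#\{\ell\in\mathcal P(u):\ell\le V,\ \ell\equiv c\ (\mathrm{mod}\ 4j)\}-\tfrac12\pi(V;4j,c)\Big|\le Z^{2/3}$$
except with probability at most $2e^{-Z^{1/3}}$. For each $Z$ there are $O(Z^3)$ triples $(V,j,c)$. By the Borel–Cantelli lemma, almost surely these inequalities all hold for every large $Z$. Their total contribution to the sum in (B) is $O(Z^{11/12})$. The Bombieri–Vinogradov theorem then gives (B) with $\theta=1/2$.

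*Condition (D).* At most $\ell^{2/3}$ elements of $\mathbb F_\ell^\times$ have order at most $\ell^{1/3}$. So the sum in (D) has expectation $\ll\sum_\ell\ell^{-13/12}<\infty$, and it converges almost surely.

Let $\Omega_g\subset\widehat{\mathbb Z}^\times$ be the set of $u$ for which there is a $u$-good pair with $N(m-1)=2g$. By Proposition 7, for almost every $u$ the set $\{g:u\in\Omega_g\}$ has density 1. Bounded convergence gives
$$\frac1x\sum_{g\le x}\Pr(u\in\Omega_g)\longrightarrow1.\tag7$$

For fixed $g$ there are finitely many pairs with $N(m-1)=2g$. Hence $\Omega_g$ is a union of reduced residue classes to a single modulus. By the prime number theorem in progressions, the primes in these classes have density $\Pr(u\in\Omega_g)$. By Proposition 3, each odd prime among them is counted by $\delta(g)$. Thus
$$\Pr(u\in\Omega_g)\le\delta(g)\le1.$$
By (7), the nonnegative function $1-\delta(g)$ has mean value zero. So, for every $\varepsilon>0$, the set of $g$ with $1-\delta(g)\ge\varepsilon$ has density zero. ∎

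## 6. The excluded classes

The exclusions in Theorem 1 come from quadratic reciprocity.

Let $p\equiv1\pmod4$. Suppose that $(m,N)$ is $p$-good and that $N(m-1)/2$ is an odd multiple of $p$. By (G2), $m$ is odd, so $m\equiv3\pmod4$. Since $p\nmid N$, we also have $m\equiv1\pmod p$. The exponent $h$ in (G1) must be odd, because $-1$ is not a square modulo $m$. Then $-p\equiv p^{h+1}$ is a square modulo $m$. This contradicts $\left(\frac{-p}m\right)=-1$.

For $p=3$, every prime in $\mathcal P(3)$ is $1$ modulo 3. So every $m$ that we construct has $3\mid m-1$.

These are obstructions to the construction above. They do not rule out supersingular curves in the excluded genera.
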